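\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Cremona groups as amalgams]{Cremona groups as amalgams\\ and the classification of cones}
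\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Mathematics Subject Classification (2020): 14E07; (Secondary) 14E05, 20E06, 20E08.}

\begin{document}

\begin{abstract}
We prove that, for every $n\geqslant3$, the Cremona group of $\PP^n$ is a non-trivial amalgamated product. One factor is the de Jonqui\`eres group, the other contains all transformations up to any prescribed degree, and their intersection is described explicitly by adjoint linear systems on $\PP^{n-1}$. We deduce that cones over hypersurfaces with big fourth adjoint can be equivalent under quadratic transformations only if their bases are Cremona equivalent. We also show that the transformations contracting only rational hypersurfaces are not generated in bounded degree, which answers two questions of Blanc and Hed\'en in characteristic zero.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

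Let $\Cr_n$ be the group of birational transformations of the complex projective space $\PP^n$. For $n=2$, two classical facts govern the subject. By the theorem of Noether and Castelnuovo, the group is generated by quadratic transformations. Moreover, its orbits on irreducible curves are controlled by the adjoint linear systems; after the work of Kumar and Murthy \cite{KuM} and Iitaka \cite{Ii}, this led to the classification of Calabri and Ciliberto \cite{CC} and to that of Mella and Polastri \cite{MP}. One would like to know what remains of this picture for $n\geqslant3$.

Hudson \cite{Hu} and Pan \cite{Pa} showed that $\Cr_n$, $n\geqslant3$, is not generated in bounded degree, by looking at the birational types of the contracted hypersurfaces. Their argument says nothing when these hypersurfaces are rational, as they always are in the plane. Let $\cG_n$ be the group generated by the linear maps and by the standard involution $\sigma_n$, which inverts all coordinates; it was studied by Kantor, Coble and Du Val. Blanc and Hed\'en \cite[\S1]{BH} found that, for $n$ odd, a quadratic monomial map $\xi_n$ lies outside $\cG_n$. They asked whether every transformation contracting only rational hypersurfaces lies in $\cG_n$ when $n$ is even, and in $\langle\cG_n,\xi_n\rangle$ for all $n$. As for the orbits, Mella \cite{Me} proved that two irreducible cones of codimension one are Cremona equivalent as soon as their general hyperplane sections are birational. Thus the Cremona class of a plane curve seems to be lost on passing to the cone.

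The closest precedent of our work is due to Blanc, Lamy and Zimmermann \cite{BLZ}. Using the relations in the Sarkisov program and the boundedness of Fano varieties, they mapped $\Cr_n$ onto free products of sums of copies of $\Z/2$. In particular $\Cr_n$ is an amalgam over the kernel of such a map. Their invariants count elementary transformations of conic bundles along subvarieties of large covering gonality, and so they do not see rational ones.

We show here that the adjoint systems of hypersurfaces in $\PP^{n-1}$ determine an explicit splitting of $\Cr_n$, similar to the splitting of $\mathrm{Aut}(\mathbb A^2)$ given by the theorem of Jung and van der Kulk. Fix a real number $t\geqslant4$. Call an irreducible hypersurface $\Gamma\subset\PP^{n-1}$ \emph{$t$-wide} if, on an embedded resolution with strict transform $\Gamma'$, the adjoint divisor $pK+q\Gamma'$ is big for some positive integers $p,q$ with $p\geqslant tq$. This depends only on the Cremona class of $\Gamma$. For example, an irreducible nodal plane curve of degree larger than $3t$ is $t$-wide, whatever its genus.

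Use affine coordinates $(y,u)=(y_1,\ldots,y_{n-1},u)$ on $\PP^n$, and let $o$ be the point at infinity of the $u$-axis. The \emph{de Jonqui\`eres group}
\[
\cJ_n=\PGL_2(\C(y))\rtimes\Cr_{n-1}
\]
consists of the transformations preserving the family of lines through $o$. Let $A$ be the ring obtained from $\C[y]$ by inverting all irreducible polynomials which do not define a $t$-wide hypersurface. It is a principal ideal domain, stable under $\Cr_{n-1}$.

\begin{mainthm}\label{thmA}
For all $n\geqslant3$ and $t\geqslant4$ there is a subgroup $\cP_n=\cP_n(t)$ of $\Cr_n$, containing every transformation of degree at most $(nt+4)/8$, such that
\[
\cP_n\cap\cJ_n=\cB_n:=\PGL_2(A)\rtimes\Cr_{n-1}
\qquad\text{and}\qquad
\Cr_n=\cP_n\ast_{\cB_n}\cJ_n .
\]
The group $\cB_n$ is a proper subgroup of both factors.
\end{mainthm}

Already for $t=4$ the group $\cP_n$ contains all quadratic transformations. No such theorem holds for $n=2$, since $\Cr_2$ is not a non-trivial amalgam (see Cornulier's appendix to \cite{CL}).

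We write $\widehat\Gamma\subset\PP^n$ for the cone over $\Gamma$ with vertex $o$.

\begin{mainthm}\label{thmB}
Let $\Gamma\subset\PP^{n-1}$ be $t$-wide and let $\phi\in\cP_n(t)$, for instance a product of quadratic transformations. Then:
\begin{enumerate}[(i)]
\item $\phi$ does not contract $\widehat\Gamma$, and $\phi(\widehat\Gamma)$ has degree at least $nt$;
\item if $\phi(\widehat\Gamma)$ is a cone $\widehat\Delta$, then $\phi\in\cJ_n$, and $\Gamma$ is Cremona equivalent to $\Delta$.
\end{enumerate}
\end{mainthm}

So, for $4$-wide plane curves, the classification of \cite{CC} is also the classification of their cones under the group generated by the quadratic transformations of space (Corollary \ref{cor:three}).

\begin{mainthm}\label{thmC}
For all $n\geqslant3$ and all $d$:
\begin{enumerate}[(i)]
\item there is a $\phi\in\Cr_n$ such that $\phi$ and $\phi^{-1}$ contract only rational hypersurfaces, and $\phi$ is not in the group generated by the transformations of degree at most $d$;
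\item there is a hypersurface of degree larger than one which is Cremona equivalent to a hyperplane, and which no element of that group contracts or maps to a hypersurface of smaller degree.
\end{enumerate}
\end{mainthm}

The case $d=2$ of (i) answers both questions of Blanc and Hed\'en in the negative.

The proofs use neither the minimal model program nor any boundedness theorem. Given a $\PP^1$-fibration of $\PP^n$ and a wide divisor in its base, we show that one of the hypersurfaces lying over that divisor is distinguished: it is where a certain resultant, viewed as a convex function on a Bruhat--Tits tree, attains its minimum. The group $\cP_n$ consists of the transformations respecting all these choices. Two ideas are borrowed. The constant $4$, and the comparison of degrees in Proposition \ref{prop:level}, are modelled on Sarkisov's rigidity theorem for conic bundles \cite{Sa}, with the wide divisor in the role of the discriminant. The minimization of a resultant on a tree is familiar from arithmetic dynamics \cite{Ru}. We obtain no information on hypersurfaces which are not $4$-wide, and we do not determine generators of $\cP_n$.

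The plan is the following. Notation is set in \S\ref{sec:prel}. In \S\ref{sec:wide} we study wide hypersurfaces and construct rational ones. The local computation with binary forms is in \S\ref{sec:tree}, and \S\ref{sec:ineq} turns it into a global inequality. In \S\ref{sec:principal} we define the distinguished hypersurfaces and the group $\cP_n$. Theorem \ref{thmA} is proved in \S\ref{sec:main}. Theorems \ref{thmB} and \ref{thmC} are proved in \S\ref{sec:appl}, together with two further applications.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}
The ground field is $\C$. We fix $n\geqslant3$ and $t\geqslant4$, and we set
\[
d_t=(nt+4)/8\geqslant2,\qquad L_0=\C(y_1,\ldots,y_{n-1}),\qquad F=L_0(u)=\C(\PP^n).
\]
The group $\Cr_n$ acts on $F$ by $\phi h=h\circ\phi^{-1}$, hence on its subspaces, subfields and valuations. The stabilizer of $L_0$ is $\cJ_n$, and $\Cr_{n-1}$ is the subgroup of $\cJ_n$ fixing $u$.

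A \emph{divisorial valuation} of a function field is the order of vanishing $\ord_E$ along a prime divisor $E$ of some smooth projective model; we identify $E$ with $\ord_E$. The ring of a valuation $v$ is denoted by $\cO_v$. The order along $E$ of a rational differential form or vector field, or of a tensor power of these, depends only on the valuation. \emph{Hypersurfaces} are always irreducible and lie in the indicated projective space.

\subsection{Linear systems and rulings}\label{ssec:rulings}
A \emph{linear system} is a non-zero finite dimensional $\C$-subspace $V\subset F$. We put
\[
\ord_EV=\min_{h\in V}\ord_Eh,\qquad \deg V=-\sum_{E\subset\PP^n}\ord_E(V)\deg E .
\]
Thus $\deg V$ is the degree of the corresponding system of hypersurfaces without fixed components. The product $VV'$ is the span of the products of elements. Let $V_0=\langle1,y_1,\ldots,y_{n-1},u\rangle$. A \emph{frame} is a system $\phi V_0$, with $\phi\in\Cr_n$; its \emph{hypersurfaces} are the valuations $\phi\ord_E$, with $E\subset\PP^n$. Note that $\deg(\phi^{-1}V_0)=\deg\phi$.

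A \emph{ruling} is a subfield $L=\phi L_0$, with $\phi\in\Cr_n$, and the frame $\phi V_0$ is then said to be \emph{adapted} to $L$. A \emph{coordinate} for $L$ is an $x\in F$ with $F=L(x)$. Given $x$, a linear system can be written as
\begin{equation}\label{eq:W}
V=h\cdot\{P(x,1)\mid P\in W\},
\end{equation}
where $h\in F^*$ and $W$ is a $\C$-space of binary forms of some degree $N$, with coefficients in $L$ and without common factor. The space $W$ is unique up to a factor in $L^*$. The number $N=N_L(V)$ is the degree of $V$ on the generic fibre $\PP^1_L$. Both $\deg$ and $N_L$ are additive on products. If $V$ is a frame, then $N_L(V)\geqslant1$, with equality when $V$ is adapted to $L$.

A divisorial valuation $E$ of $F$ is \emph{horizontal} if it is trivial on $L$; these are the closed points of $\PP^1_L$. Otherwise $\ord_E|_L=e\,v$, where $e\geqslant1$ and $v$ is a valuation of $L$ onto $\Z$. Passing from $F$ to $L$ lowers the transcendence degree of the residue field by at most one, so $v$ is divisorial by Zariski's criterion \cite[Lemma 2.45]{KM}. We say that $E$ \emph{lies over $v$ with index $e$}.

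\section{Adjoint systems and wide hypersurfaces}\label{sec:wide}

Let $L$ be a ruling and $v$ a divisorial valuation of $L$. For positive integers $p,q$, let $\Ad_{p,q}(v)$ be the space of forms $\omega\in(\Omega_L^{n-1})^{\otimes p}$ such that
\[
\ord_v\omega\geqslant-q,\qquad \ord_{v'}\omega\geqslant0\quad\text{for every divisorial } v'\neq v .
\]
On a smooth projective model on which $v$ is a smooth divisor $\Gamma'$, this is $H^0(pK+q\Gamma')$. We say that $v$ is \emph{$t$-wide}, or simply \emph{wide}, if for some $p\geqslant tq$ the ratios of non-zero elements of $\Ad_{p,q}(v)$ generate a field of transcendence degree $n-1$. A \emph{marked ruling} is a pair $(L,v)$ with $v$ wide. The group $\Cr_n$ permutes the marked rulings.

\begin{lemma}\label{lem:wide}
\begin{enumerate}[(i)]
\item A wide valuation of $L_0$ is a hypersurface of $\PP^{n-1}$ which is not a cone. In particular it is not a hyperplane.
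\item A hypersurface $\Gamma\subset\PP^{n-1}$ with points of multiplicity at most $\mu$ is wide if $\deg\Gamma>n\max\{\mu,t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $v$ is not a hypersurface, the forms in $\Ad_{p,q}(v)$ are regular on $\PP^{n-1}$, hence zero. If $v$ is a cone, blow up a point of its vertex. The general line through that point has degree $-2p$ on $pK+q\Gamma'$, so again $\Ad_{p,q}(v)=0$.

(ii) Choose $p,q$ with $\max\{\mu,t\}\leqslant p/q<(\deg\Gamma)/n$. Then $pK+q\Gamma$ is very ample, and it suffices to check that its sections are regular along every exceptional valuation. Such a valuation is reached by blowing up its centre repeatedly \cite[Lemma 2.45]{KM}. At each step we may shrink, so that the centre is smooth and the strict transform of $\Gamma$ is equimultiple along it. Then the multiplicities remain at most $\mu$, and inductively the form has order at least $p-q\mu\geqslant0$ along the new exceptional divisor.
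\end{proof}

By (i), the ring $A$ of the Introduction is the intersection of the rings $\cO_v$ over all wide valuations $v$ of $L_0$. So it is stable under $\Cr_{n-1}$.

\begin{lemma}\label{lem:pid}
The ring $A$ is a principal ideal domain. Its localizations at non-zero primes are the rings $\cO_v$, with $v$ wide.
\end{lemma}

\begin{proof}
A prime of $\C[y]$ of height at least two contains an irreducible polynomial in $y_1,\ldots,y_{n-2}$ alone. This defines a cone, so it is invertible in $A$. Hence $A$ is a noetherian factorial domain of dimension at most one.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $\Gamma_k\subset\PP^{n-1}$ be the image of the hyperplane $\sum x_i=0$ under the map $(x_i)\mapsto(x_i^k)$. Then $\Gamma_k$ is rational, has degree $k^{n-2}$, and has points of multiplicity at most $3k^{n-3}$. In particular it is wide for $k>nt$.
\end{proposition}

\begin{proof}
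Put $r=n-1$. The map is a Galois cover, whose group consists of the $r$-tuples $\zeta$ of $k$-th roots of unity. The $k^r$ translates of the hyperplane are distinct. So the hyperplane maps birationally onto $\Gamma_k$, and the equation of $\Gamma_k$ pulls back to
\[
\prod_\zeta(x_0+\zeta_1x_1+\cdots+\zeta_rx_r).
\]
This gives the degree. Let $x$ be a preimage of a point of $\Gamma_k$.

Suppose that some $x_i$ is zero. At most $k^{r-1}$ factors vanish at $x$. Move the image point along an arc on which the zero coordinates are general multiples of the parameter and the others are constant. Each vanishing factor has order $1/k$ along this arc, so the multiplicity is at most $k^{r-2}$.

If no $x_i$ is zero, the cover is \'etale at $x$, and the multiplicity is the number of vanishing factors. Choose $\zeta_3,\ldots,\zeta_r$ and set $c=x_0+\sum_{i\geqslant3}\zeta_ix_i$. If $c\neq0$, the equation $\zeta_1x_1+\zeta_2x_2=-c$ has at most two solutions, because two circles with distinct centres meet in at most two points. The case $c=0$ does not occur for $r=2$. For $r\geqslant3$ it occurs for at most $k^{r-3}$ choices, each giving at most $k$ solutions. The total is at most $3k^{r-2}$.

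The last assertion follows from Lemma \ref{lem:wide}, (ii).
\end{proof}

\section{Binary forms and the Bruhat--Tits tree}\label{sec:tree}

Let $M\supset\C$ be a field with a valuation $v$ onto $\Z$, trivial on $\C$, with ring $\cO$, uniformizer $z$ and residue field $\kappa$. Recall that
\[
\cT(M,v)=\GL_2(M)/M^*\GL_2(\cO)
\]
is the set of vertices of a tree \cite[Ch.~II, \S1]{Se}. The neighbours of $w=[g]$ are the vertices $w_\xi=[g\,h\diag(z,1)]$, for $\xi\in\PP^1(\kappa)$, where $h\in\GL_2(\cO)$ has second column reducing to $\xi$.

Let $W$ be a finite dimensional $\C$-space of binary forms of degree $N\geqslant1$ over $M$, without common factor. Choose coprime $P,Q\in W$ and let $R=\Res(P,Q)\in M^*$. Denote by $v(W\circ g)$ the least valuation of a coefficient of a form in $W\circ g$. The functions
\[
\Phi([g])=\frac N2\,v(\det g)-v(W\circ g),\qquad
\rho(w)=\frac{v(R)}{N^2}+\frac2N\,\Phi(w)
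\]
are well defined on the vertices. The \emph{slope} of an oriented edge $(w,w')$ is $\Phi(w')-\Phi(w)$, and an edge of slope zero is called \emph{level}. A \emph{centre} is a vertex such that $\Phi$ increases strictly along every geodesic starting from it. If a centre exists, it is unique and no edge is level.

\begin{lemma}\label{lem:slope}
Let $w=[g]$, and write the slope of $(w,w_\xi)$ as $N/2-\mu_\xi$. Then:
\begin{enumerate}[(i)]
\item $\mu_\xi$ is a non-negative integer and, if $W$ is scaled so that $v(W\circ g)=0$, the reduction of every form in $W\circ g$ vanishes at $\xi$ to order at least $\mu_\xi$;
\item $\Phi$ is convex along geodesics;
\item $\rho(w)\geqslant(\mu_\xi/N)^2\geqslant0$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scaling $W$ changes neither the slopes nor $\rho$. So we may assume $v(W\circ g)=0$ and, for a given $\xi$, that $h=1$. Write the forms in $W\circ g$ as $\sum c_iX^iY^{N-i}$. Then $\mu:=\mu_\xi$ is the minimum of $v(c_i)+i$ over all forms and all $i$. This proves (i). Some reduction is non-zero, so $\mu_\xi+\mu_{\xi'}\leqslant N$ for $\xi\neq\xi'$, which is (ii).

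Since $\Res(P\circ g,Q\circ g)=(\det g)^{N^2}R$, the valuation of this resultant is $N^2\rho(w)$. Its Sylvester matrix has columns indexed by $0\leqslant l<2N$, and two rows $(c_{l-j})_l$ for each $0\leqslant j<N$. Writing $a_+=\max\{a,0\}$, one has
\[
v(c_{l-j})\geqslant(\mu-l+j)_+\geqslant(2\mu-l)_+-(\mu-j)_+ .
\]
As $\mu\leqslant N$, every term of the determinant has valuation at least $\mu(2\mu+1)-\mu(\mu+1)=\mu^2$.
\end{proof}

If $(M',v')$ is an extension of $(M,v)$ in which $z$ is still a uniformizer, then $\cT(M,v)$ is a subtree of $\cT(M',v')$, and $\Phi,\rho$ extend to the latter.

\begin{lemma}\label{lem:centre}
In this situation, a vertex $w'$ of $\cT(M',v')$ with $\rho(w')<1/4$ belongs to $\cT(M,v)$ and is a centre.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slope}, (iii), all edges starting from $w'$ have positive slope. So $w'$ is a centre, by convexity. Let $w$ be the vertex of $\cT(M,v)$ nearest to $w'$, and suppose $w\neq w'$. The edge $(w,w_\xi)$ pointing towards $w'$ has negative slope. By Lemma \ref{lem:slope}, (i), a non-zero form of degree $N$ over $\kappa$ vanishes at $\xi$ to order larger than $N/2$. Such a root is unique, hence rational over $\kappa$. So $w_\xi\in\cT(M,v)$, against the choice of $w$.
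\end{proof}

Let now $(L,v)$ be a marked ruling, with a coordinate $x$. Sending $[g]$ to $g^{-1}x$, where matrices act by fractional linear transformations, we identify $\cT(L,v)$ with the set of all coordinates modulo $\PGL_2(\cO_v)$. Each vertex has a \emph{Gauss valuation}: it is the unique extension of $v$ to $F$ for which the corresponding coordinates have residues transcendental over the residue field of $v$.

A linear system $V$ with $N_L(V)\geqslant1$ defines, by \eqref{eq:W}, a function $\Phi$ on $\cT(L,v)$. Changing $x$ or $W$ changes $\Phi$ by a constant. So the slope $s_V(\alpha)$ of an oriented edge $\alpha$ is intrinsic, and Gauss' lemma gives
\begin{equation}\label{eq:additive}
s_{VV'}(\alpha)=s_V(\alpha)+s_{V'}(\alpha).
\end{equation}

\section{The basic inequality}\label{sec:ineq}

Fix a marked ruling $(L,v)$, integers $p\geqslant tq$ as in the definition of a wide valuation, and a non-zero $\omega\in\Ad_{p,q}(v)$. Let $V$ be a linear system with $N=N_L(V)\geqslant1$, and let $x,W,R$ be as above. Scale $V$ so that $h=1$ in \eqref{eq:W}. For a divisorial valuation $E$ of $F$, set
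\[
c(E)=\frac1p\ord_E\bigl(\omega\wedge(dx)^p\bigr)+\frac1{N^2}\ord_ER-\frac2N\ord_EV .
\]
Here $\omega\wedge(dx)^p$ is a rational $p$-canonical form of $F$. Taking degrees on $\PP^n$, and on the generic fibre of any ruling $L'$, we find
\begin{align}
\sum_{E\subset\PP^n}c(E)\deg E&=\frac{2\deg V}{N}-(n+1),\label{eq:degP}\\
\sum_{E\in\PP^1_{L'}}c(E)\,[\C(E):L']&=\frac{2N_{L'}(V)}{N}-2.\label{eq:degL}
\end{align}

\subsection{The local estimate}
Let $E$ lie over a valuation $v'$ of $L$ with index $e$, and let $z$ be a uniformizer of $E$. Let $b$ be the order along $E$ of the $L$-derivation $\partial/\partial x$. We attach to $E$ the vertex
\[
w_E=[g_E]\in\cT(F,\ord_E),\qquad g_E=\begin{pmatrix}z^{-b}&x\\0&1\end{pmatrix},
\]
which does not depend on $V$. We regard $W$ as a space of forms over $F$, so that $\rho(w_E)$ is defined.

\begin{lemma}\label{lem:local}
With this notation,
\begin{equation}\label{eq:rho}
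\rho(w_E)=\frac1{N^2}\ord_ER-b-\frac2N\ord_EV .
\end{equation}
Regarding $\omega$ as an element of $(\Omega^{n-1}_F)^{\otimes p}$, one has
\begin{equation}\label{eq:omega}
c(E)=\frac1p\ord_E\omega+\rho(w_E),\qquad \frac1p\ord_E\omega\geqslant e-1+\frac ep\ord_{v'}\omega .
\end{equation}
\end{lemma}

\begin{proof}
The derivation $\partial=z^{-b}\partial/\partial x$ preserves $\cO_E$. It kills a uniformizer of $v'$, which is $z^e$ times a unit. Hence $\partial z\in z\cO_E$, and so $\ord_E(\partial f/\partial x)\geqslant\ord_Ef+b$ for all $f\in F$. For $G\in W$, put $f=G(x,1)$. By Taylor's formula,
\[
G\circ g_E=\sum_{i=0}^N\frac{z^{-bi}}{i!}\,\frac{\partial^if}{\partial x^i}\,X^iY^{N-i}.
\]
The least order of a coefficient is therefore $\ord_Ef$. This gives $\Phi(w_E)=-Nb/2-\ord_EV$, whence \eqref{eq:rho}.

Contraction of $\omega\wedge(dx)^p$ with $\partial/\partial x$ in each factor gives $\pm\omega$. Thus $\ord_E(\omega\wedge(dx)^p)=\ord_E\omega-pb$, and the equality in \eqref{eq:omega} follows. Finally write $\omega=a\,(dz_1\wedge\cdots\wedge dz_{n-1})^{\otimes p}$, where the $z_i$ are local coordinates at a general point of the divisor $v'=\{z_1=0\}$. Then $\ord_Ea=e\ord_{v'}\omega$ and $\ord_E(dz_1)\geqslant e-1$, which proves the inequality.
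\end{proof}

We say that $E$ is \emph{special} if it lies over $v$ with index $1$ and $\rho(w_E)<1/4$.

\begin{lemma}\label{lem:special}
\begin{enumerate}[(i)]
\item If $E$ does not lie over $v$, then $c(E)\geqslant0$.
\item If $E$ lies over $v$ with index $e$ and is not special, then $c(E)\geqslant e(1/4-1/t)\geqslant0$.
\item If $E$ is special, then $c(E)\geqslant-1/t$, the vertex $w_E$ is the centre of $V$ in $\cT(L,v)$, and $E$ is its Gauss valuation. In particular there is at most one special valuation.
\end{enumerate}
\end{lemma}

\begin{proof}
If $E$ is horizontal, then $c(E)=0$: all three terms vanish, except at $x=\infty$, where they are $-2$, $0$ and $2$. For the other valuations we use \eqref{eq:omega} and $\rho\geqslant0$. This gives (i), and $c(E)\geqslant e-1-e/t+\rho(w_E)$ for $E$ over $v$. The inequalities in (ii) and (iii) follow, since $e-1\geqslant e/4$ for $e\geqslant2$.

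Let $E$ be special. By Lemma \ref{lem:centre}, $w_E$ is the centre, and $w_E=[g]$ with $g\in\GL_2(L)$. Let $(x_1,x_2)^T=g^{-1}(x,1)^T$. Since $\partial$ kills $L$, there is a $\lambda\in F^*$ with
\[
g^{-1}g_E=\begin{pmatrix}\partial x_1&x_1\\\partial x_2&x_2\end{pmatrix}\in\lambda\GL_2(\cO_E).
\]
Exchanging the rows if necessary, we may assume that $x_2/\lambda$ is a unit. Then the coordinate $x'=x_1/x_2$ represents $w_E$, it belongs to $\cO_E$, and $\partial x'=\det(g^{-1}g_E)/x_2^2$ is a unit. Now $\partial$ induces a derivation of $\C(E)$ which kills the residue field of $v$, but not the residue of $x'$. So this residue is transcendental over that field, and $E$ is the Gauss valuation of $w_E$.
\end{proof}

\subsection{Global consequences}
Let $\delta=\sum e\deg E$, the sum being taken over the hypersurfaces $E\subset\PP^n$ which lie over $v$, each with its index $e$. We claim that
\begin{equation}\label{eq:delta}
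\delta\geqslant nt .
\end{equation}
Indeed, $\Omega_L^{n-1}$ spans a saturated invertible subsheaf $\cO(-j)$ of $\Omega^{n-1}_{\PP^n}\simeq T_{\PP^n}(-n-1)$, and $j\geqslant n$ by the Euler sequence. The form $\omega$ is a rational section of $\cO(-pj)$. It is regular along horizontal hypersurfaces, so by \eqref{eq:omega} its polar divisor has degree at most $q\delta$. Hence $q\delta\geqslant pn$.

\begin{proposition}\label{prop:small}
If $\deg V<d_t\,N_L(V)$, then some hypersurface of $\PP^n$ is special. In particular $V$ has a centre in $\cT(L,v)$, and no level edge.
\end{proposition}

\begin{proof}
Otherwise \eqref{eq:degP}, \eqref{eq:delta} and Lemma \ref{lem:special} give
\[
\frac{2\deg V}{N}-(n+1)\geqslant\Bigl(\frac14-\frac1t\Bigr)\delta\geqslant\frac{nt}4-n,
\]
that is, $\deg V\geqslant d_tN$.
\end{proof}

\begin{proposition}\label{prop:level}
If $V$ has a level edge in $\cT(L,v)$, then $N_{L'}(V)>N_L(V)$ for every ruling $L'\neq L$.
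\end{proposition}

\begin{proof}
There is no centre, hence no special valuation. So $c(E)\geqslant0$ for all $E$, whatever the non-zero form $\omega\in\Ad_{p,q}(v)$. Suppose that $N_{L'}(V)\leqslant N$. By \eqref{eq:degL}, $c(E)=0$ for all closed points $E$ of $\PP^1_{L'}$ and all $\omega$. Thus the ratio of two such forms has no zeros or poles on $\PP^1_{L'}$, and so lies in $L'$. Since $v$ is wide, $L\cap L'$ has transcendence degree $n-1$. As $L$ and $L'$ are algebraically closed in $F$, they coincide.
\end{proof}

\section{Principal components}\label{sec:principal}

Proposition \ref{prop:small} applies to $V_0$ and every marked ruling. Acting with $\Cr_n$, we see that every frame $V$ has a centre
\[
w_V(L,v)\in\cT(L,v)
\]
for every marked ruling $(L,v)$, and that its Gauss valuation is a hypersurface of the frame $V$. We call this hypersurface the \emph{principal component} of $(L,v)$ in $V$. By construction,
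\[
w_{\phi V}(\phi L,\phi v)=\phi\,w_V(L,v)\qquad\text{for all }\phi\in\Cr_n .
\]
We define $\cP_n$ to be the stabilizer of the function $w_{V_0}$, that is,
\[
\cP_n=\cP_n(t)=\{\phi\in\Cr_n\mid w_{\phi V_0}(L,v)=w_{V_0}(L,v)\ \text{for all marked rulings }(L,v)\}.
\]
Centres do not depend on $t$, so $\cP_n(t)\subset\cP_n(t')$ if $t\leqslant t'$.

\begin{example}\label{ex:cone}
Let $L=L_0$ and let $v$ be a wide hypersurface $\Gamma$. For $V_0$ and $x=u$ one has $W=\langle X,Y,y_1Y,\ldots,y_{n-1}Y\rangle$, and we may take $R=1$. Then $\rho=0$ at the vertex of the coordinate $u$. So this vertex is $w_{V_0}(L_0,v)$, and the principal component is the cone $\widehat\Gamma$.
\end{example}

Suppose that two frames $V,V'$ have different centres in $\cT(L,v)$. Let $\alpha$ be the first edge of the geodesic from $w_V(L,v)$ to $w_{V'}(L,v)$. Then $s_V(\alpha)>0>s_{V'}(\alpha)$. By \eqref{eq:additive},
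\begin{equation}\label{eq:cross}
\alpha\text{ is level for }V^aV'^{\,b},\text{ for some positive integers }a,b .
\end{equation}
We say that two frames \emph{agree at $L$} if they have the same centre in $\cT(L,v)$ for every wide $v$.

\begin{proposition}\label{prop:compare}
\begin{enumerate}[(i)]
\item Every transformation of degree at most $d_t$ belongs to $\cP_n$.
\item Two frames adapted to $L$ agree at all rulings other than $L$.
\item Two frames have different centres for only finitely many marked rulings.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\deg\phi\leqslant d_t$ and $V'=\phi^{-1}V_0$. For $a,b>0$ and every ruling $L$, the system $U=V_0^aV'^{\,b}$ satisfies
\[
\deg U\leqslant a+bd_t<d_t(a+b)\leqslant d_tN_L(U).
\]
By Proposition \ref{prop:small} it has no level edge. So $V_0$ and $V'$ have the same centres, by \eqref{eq:cross}.

(ii) Let $V,V'$ be the two frames. For every ruling $L'$ one has $N_{L'}(V^aV'^{\,b})\geqslant a+b=N_L(V^aV'^{\,b})$. Apply \eqref{eq:cross} and Proposition \ref{prop:level}.

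(iii) We may assume that the frames are $V_0$ and $V'$. If they disagree at $L$, then $L$ is the only ruling minimizing $aN_L(V_0)+bN_L(V')$, for some $a,b>0$. So the pairs $(N_L(V_0),N_L(V'))$ attached to distinct such rulings are incomparable for the product order on $\mathbb N^2$. Hence there are finitely many of these rulings.

Fix one of them, and a coordinate $x$. For each wide $v$ there is a hypersurface $E\subset\PP^n$ over $v$, with index $1$, such that $w_E=w_{V_0}(L,v)$. For all but finitely many $E\subset\PP^n$, the three terms on the right of \eqref{eq:rho}, computed for $V'$, are zero. Such an $E$ is special for $V'$ as well, so $w_E=w_{V'}(L,v)$.
\end{proof}

\begin{lemma}\label{lem:adapted}
\begin{enumerate}[(i)]
\item One has $\cP_n\cap\cJ_n=\cB_n$.
\item Given a frame $V$ and a ruling $L$, there is a frame adapted to $L$ which agrees with $V$ at $L$.
\end{enumerate}
\end{lemma}

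\begin{proof}
(i) Let $\phi\in\cJ_n$. The frames $V_0$ and $\phi V_0$ agree off $L_0$, by Proposition \ref{prop:compare}, (ii). By Example \ref{ex:cone}, the centre $w_{\phi V_0}(L_0,v)$ is the vertex of the coordinate $\phi u$. So $\phi\in\cP_n$ if and only if $\phi u=gu$ with $g\in\PGL_2(\cO_v)$ for all wide $v$. Representing $g$ by a matrix with coprime entries in $A$, we see that this means $g\in\PGL_2(A)$.

(ii) We may assume $L=L_0$, with coordinate $u$. Write $w_V(L_0,v)=[g_v]$. By Proposition \ref{prop:compare}, (iii), we can take $g_v=1$ for almost all $v$. By Lemma \ref{lem:pid}, the $A$-module $\bigcap_vg_v\cO_v^2$ is free of rank two, with localizations $g_v\cO_v^2$. If the columns of $g$ form a basis of it, then $[g]=[g_v]$ for all $v$. The frame $\langle1,y_1,\ldots,y_{n-1},g^{-1}u\rangle$ is as required.
\end{proof}

\section{The main theorem}\label{sec:main}

We now prove Theorem \ref{thmA}. The assertions on degrees and on $\cP_n\cap\cJ_n$ are Proposition \ref{prop:compare}, (i), and Lemma \ref{lem:adapted}, (i). Linear maps moving $o$ lie in $\cP_n\setminus\cB_n$. Also $\cB_n\neq\cJ_n$, because wide hypersurfaces exist. It remains to prove that the two factors generate $\Cr_n$, and that no reduced word in them is trivial (see \cite[Ch.~I, \S1]{Se}).

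\subsection{Generation}

\begin{proposition}\label{prop:generation}
The groups $\cP_n$ and $\cJ_n$ generate $\Cr_n$.
\end{proposition}

\begin{proof}
Let $\phi\in\Cr_n$ and $V=\phi V_0$. We use induction on the number of rulings at which $V_0$ and $V$ disagree. If there is none, then $\phi\in\cP_n$.

Otherwise, consider the finitely many marked rulings for which the centres differ. For each of them take the first edge $\alpha$ from the centre of $V_0$ towards that of $V$, and the positive rational number $-s_{V_0}(\alpha)/s_V(\alpha)$. Let $b/a$ be the least of these numbers, attained at $(L,v)$, and put $U=V_0^aV^b$. Then $U$ has a level edge in $\cT(L,v)$.

By Lemma \ref{lem:adapted}, (ii), there are $\psi_1,\psi_2\in\Cr_n$ with $\psi_iL_0=L$, such that $V_1=\psi_1V_0$ agrees with $V_0$ at $L$, and $V_2=\psi_2V_0$ agrees with $V$ at $L$. We claim that $V_1$ agrees with $V_0$ at every ruling $L'\neq L$ too.

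By Proposition \ref{prop:level}, one has $N_L(U)<N_{L'}(U)$. Since $N_L(V_1)=1$, the same inequality holds for the systems $U^iV_1^j$, with $i>0$ and $j\geqslant0$. By the same proposition, none of these systems has a level edge in the tree of a marked ruling $(L',v')$. Let $\beta$ be any edge starting from $w_{V_0}(L',v')$, so that $s_{V_0}(\beta)>0$. Then
\[
s_U(\beta)=a\,s_{V_0}(\beta)+b\,s_V(\beta)\geqslant0 .
\]
This is clear if $s_V(\beta)\geqslant0$. If $s_V(\beta)<0$, then $\beta$ points towards the centre of $V$, and the inequality follows from the minimality of $b/a$. As $\beta$ is not level for $U$, we get $s_U(\beta)>0$. If $s_{V_1}(\beta)$ were negative, $\beta$ would be level for some $U^iV_1^j$. So $s_{V_1}(\beta)\geqslant0$ for all such $\beta$, which forces $w_{V_1}(L',v')=w_{V_0}(L',v')$. The claim is proved.

Thus $\psi_1\in\cP_n$ and $\psi_2\in\psi_1\cJ_n$. By Proposition \ref{prop:compare}, (ii), the frame $V_2$ agrees with $V_1$, hence with $V_0$, off $L$. So $V_2$ and $V$ disagree at fewer rulings than $V_0$ and $V$ do. The induction hypothesis applies to $\psi_2^{-1}\phi$.
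\end{proof}

\subsection{Absence of relations}

\begin{proposition}\label{prop:free}
Let $k\geqslant1$, let $\tau_1,\ldots,\tau_k\in\cJ_n\setminus\cB_n$, let $\pi_1\in\cP_n$, and let $\pi_2,\ldots,\pi_k\in\cP_n\setminus\cB_n$. Then $\pi_1\tau_1\cdots\pi_k\tau_k\notin\cP_n$.
\end{proposition}

\begin{proof}
For $1\leqslant i\leqslant k$ put $\gamma_i=\pi_1\tau_1\cdots\tau_{i-1}\pi_i$, and
\[
L_i=\gamma_iL_0,\qquad V_i'=\gamma_iV_0,\qquad V_i=\gamma_i\tau_iV_0 .
\]
The frames $V_{i-1}$ and $V_i'$ agree at all rulings. The frames $V_i'$ and $V_i$ are adapted to $L_i$, and $\tau_i\notin\cP_n$. Hence
\begin{equation}\label{eq:step}
V_{i-1}\text{ and }V_i\text{ disagree at }L_i\text{ and at no other ruling.}
\end{equation}
For $1\leqslant i<k$ one has $L_i\neq L_{i+1}$, because $\pi_{i+1}\notin\cJ_n$.

We claim that $L_1,\ldots,L_k$ are distinct. Otherwise choose $i<l$ with $L_i=L_l$ and $l-i$ minimal; then $l\geqslant i+2$. The frames $V_i$ and $V_l'$ are adapted to $L_i$, so they agree at $L_{i+1}$. Hence so do $V_i$ and $V_{l-1}$. But $L_{i+1}$ occurs exactly once among $L_{i+1},\ldots,L_{l-1}$, and this contradicts \eqref{eq:step}.

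It now follows from \eqref{eq:step} that $V_0$ and $V_k$ disagree at $L_1$.
\end{proof}

This completes the proof of Theorem \ref{thmA}.

\section{Applications}\label{sec:appl}

\subsection{Classification of cones}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(L,v)$ be the image of $(L_0,\ord_\Gamma)$ under $\phi$. By Example \ref{ex:cone} and the definition of $\cP_n$, the valuation $\phi\ord_{\widehat\Gamma}$ is the principal component of $(L,v)$ in $V_0$. So it is a hypersurface $D\subset\PP^n$. This says that $\widehat\Gamma$ is not contracted and has image $D$.

(i) Apply \S\ref{sec:ineq} to $V_0$ and $(L,v)$. The only special valuation is $D$, so \eqref{eq:degP} and Lemma \ref{lem:special} give $\deg D\geqslant t(n+1-2/N)$. This suffices if $N\geqslant2$.

If $N=1$, then $\rho$ takes integer values, so it vanishes at the centre. This means that, after rescaling $V_0$, the centre is represented by a coordinate $x$ such that
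\[
1,x\in V_0\subset\cO_v+\cO_vx .
\]
Let $E\subset\PP^n$ be a hypersurface over $v$. Replacing $x$ by $1/x$ and $V_0$ by $V_0/x$ if necessary, we may assume $\ord_Ex\geqslant0$. Then $V_0$ is the space of affine linear functions on a chart meeting $E$, so its residues generate $\C(E)$. Hence the residue of $x$ is transcendental over the residue field of $v$, and $E=D$. Thus $\deg D=\delta\geqslant nt$, by \eqref{eq:delta}.

(ii) Suppose that $D=\widehat\Delta$. By (i) it is not the hyperplane at infinity, so it has an affine equation $f(y)=0$. The frame $V'=\langle1,y_1,\ldots,y_{n-1},fu\rangle$ is adapted to $L_0$. The map $(y,u)\mapsto(y,fu)$ contracts $D$, so $D$ is not a hypersurface of $V'$. Therefore $w_{V'}(L,v)\neq w_{V_0}(L,v)$, and $L=L_0$ by Proposition \ref{prop:compare}, (ii). So $\phi\in\cJ_n$, and its image in $\Cr_{n-1}$ sends $\Gamma$ to $\Delta$.
\end{proof}

The involution $\sigma_n$ is the product of the $n$ quadratic maps which invert one affine coordinate each. Hence $\cG_n\subset\cP_n(4)$.

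\begin{corollary}\label{cor:three}
Let $\Gamma,\Delta$ be irreducible plane curves, with $\Gamma$ $4$-wide. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Gamma$ and $\Delta$ are Cremona equivalent;
\item $\widehat\Gamma$ and $\widehat\Delta$ are equivalent under $\cG_3$;
\item $\widehat\Gamma$ and $\widehat\Delta$ are equivalent under the group generated by the linear and quadratic transformations of $\PP^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (ii) implies (iii), and (iii) implies (i) by Theorem \ref{thmB}. Linear maps of the plane lift to linear maps fixing $o$, and $\sigma_2$ lifts to $\sigma_3$. By the Noether--Castelnuovo theorem, every element of $\Cr_2$ therefore lifts to $\cG_3\cap\cJ_3\subset\cB_3$. Such a lift respects principal components, so (i) implies (ii) by Example \ref{ex:cone}.
\end{proof}

\begin{corollary}\label{cor:minimal}
Let $\Gamma\subset\PP^{n-1}$ have points of multiplicity at most $\mu$, and degree larger than $n\max\{\mu,t\}$. Then $\widehat\Gamma$ has minimal degree in its orbit under $\cP_n(t)$.
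\end{corollary}

\begin{proof}
By Lemma \ref{lem:wide}, $\Gamma$ is $t'$-wide for $t\leqslant t'<(\deg\Gamma)/n$. Since $\cP_n(t)\subset\cP_n(t')$, Theorem \ref{thmB}, (i), applies for all these $t'$.
\end{proof}

\subsection{The questions of Blanc and Hed\'en}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $t\geqslant4$ with $d_t\geqslant d$, so that $\cP_n(t)$ contains the group generated by the transformations of degree at most $d$. Let $k>nt$, and let $f(y)$ be an affine equation of the wide rational hypersurface $\Gamma_k$ of Proposition \ref{prop:rational}.

(i) The transformation
\begin{equation}\label{eq:example}
\phi(y,u)=(y,f(y)\,u)
\end{equation}
is an automorphism of the complement of $\widehat\Gamma_k$ and of the hyperplane at infinity. Both of these hypersurfaces are rational. As $f$ is not a unit of $A$, one has $\phi\in\cJ_n\setminus\cB_n$, hence $\phi\notin\cP_n(t)$.

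(ii) The general hyperplane section of $\widehat\Gamma_k$ is rational. By Mella's theorem \cite{Me}, recalled in the Introduction, $\widehat\Gamma_k$ is Cremona equivalent to a hyperplane. Now apply Theorem \ref{thmB}, (i), and Corollary \ref{cor:minimal}.
\end{proof}

\begin{remark}
For $d=2$ one may take $t=4$ and $k=4n+1$. In $\PP^3$ this gives a transformation of degree $14$, where $f$ is the equation of the curve $s\mapsto(s^{13},-(1+s)^{13})$.

The map \eqref{eq:example} and the parametrization of $\Gamma_k$ are defined over $\mathbb Q$. A factorization over any field of characteristic zero is defined over a finitely generated subfield, which embeds in $\C$. So the questions of \cite{BH} have a negative answer over all such fields.

The same proof applies to $(y,u)\mapsto(y,u+1/f(y))$. This map has affine Jacobian $1$, so the parity obstruction of \cite{BH} also vanishes on it.
\end{remark}

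\subsection{Quotients and conjugacy}
Let $\mathcal W$ be the set of Cremona classes of $4$-wide hypersurfaces of $\PP^{n-1}$. The next statement gives another proof of the theorem of \cite{BLZ} that $\Cr_n$ is not simple, with an explicit index set which includes rational hypersurfaces.

\begin{corollary}
There is a surjective homomorphism
\[
\varepsilon\colon\Cr_n\longrightarrow\bigoplus_{\mathcal W}\Z/2,
\]
trivial on $\cP_n(4)$, which sends $(y,u)\mapsto(\psi(y),g(y)u)$, where $\psi\in\Cr_{n-1}$ and $g\in\GL_2(L_0)$, to $\sum_\Gamma\ord_\Gamma(\det g)\,[\Gamma]$. The sum runs over the $4$-wide hypersurfaces $\Gamma$.
\end{corollary}

\begin{proof}
The formula defines a surjective homomorphism on $\cJ_n$, because $\Cr_{n-1}$ permutes the wide hypersurfaces of each class. It is trivial on $\cB_n$, so it extends by Theorem \ref{thmA}.
\end{proof}

\begin{corollary}
Suppose that $\tau\in\cJ_n$ is not conjugate in $\cJ_n$ to an element of $\cB_n$. Then $L_0$ is the only ruling preserved by $\tau$. Hence the centralizer of $\tau$ in $\Cr_n$ lies in $\cJ_n$, and an element of $\cJ_n$ which is conjugate to $\tau$ in $\Cr_n$ is so in $\cJ_n$.
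\end{corollary}

\begin{proof}
Rulings are the cosets of $\cJ_n$, and so they are vertices of the Bass--Serre tree of the amalgam. By hypothesis $\tau$ fixes the vertex $L_0$ and no edge through it. Therefore it fixes no other vertex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} J.~Blanc and I.~Hed\'en, \emph{The group of Cremona transformations generated by linear maps and the standard involution}, Ann. Inst. Fourier \textbf{65} (2015), 2641--2680.

\bibitem{BLZ} J.~Blanc, S.~Lamy and S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021), 211--318.

\bibitem{CC} A.~Calabri and C.~Ciliberto, \emph{Birational classification of curves on rational surfaces}, Nagoya Math. J. \textbf{199} (2010), 43--93.

\bibitem{CL} S.~Cantat and S.~Lamy, \emph{Normal subgroups in the Cremona group}, with an appendix by Y.~de Cornulier, Acta Math. \textbf{210} (2013), 31--94.

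\bibitem{Hu} H.~P.~Hudson, \emph{Cremona transformations in plane and space}, Cambridge University Press, 1927.

\bibitem{Ii} S.~Iitaka, \emph{Birational geometry of plane curves}, Tokyo J. Math. \textbf{22} (1999), 289--321.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{KuM} N.~M.~Kumar and M.~P.~Murthy, \emph{Curves with negative self-intersection on rational surfaces}, J. Math. Kyoto Univ. \textbf{22} (1982/83), 767--777.

\bibitem{Me} M.~Mella, \emph{Equivalent birational embeddings III: cones}, Rend. Semin. Mat. Univ. Politec. Torino \textbf{71} (2013), 463--472.

\bibitem{MP} M.~Mella and E.~Polastri, \emph{Equivalent birational embeddings II: divisors}, Math. Z. \textbf{270} (2012), 1141--1161.

\bibitem{Pa} I.~Pan, \emph{Une remarque sur la g\'en\'eration du groupe de Cremona}, Bol. Soc. Brasil. Mat. \textbf{30} (1999), 95--98.

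\bibitem{Ru} R.~Rumely, \emph{The minimal resultant locus}, Acta Arith. \textbf{169} (2015), 251--290.

\bibitem{Sa} V.~G.~Sarkisov, \emph{Birational automorphisms of conic bundles}, Math. USSR Izv. \textbf{17} (1981), 177--202.

\bibitem{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
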